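\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Past and future of Landau damped solutions]{Past and future states of Landau damped solutions of the two-species Vlasov-Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study which homogeneous states of an electron-ion plasma on the three-dimensional torus can be the weak limits, as $t\to-\infty$ and as $t\to+\infty$, of the same solution. We prove that, up to an arbitrarily small error on the two states, the conservation of masses, momentum and energy is the only restriction. The states need not be close, regular or linearly stable. The connecting solution is smooth and positive, and its electric field is small and compactly supported in time.
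\end{abstract}
\maketitle

\section{Introduction}
On the torus $\T^3=(\R/2\pi\Z)^3$, with normalized measure, a collisionless plasma of ions and electrons obeys the Vlasov-Poisson system
\begin{equation}\label{VP}
\begin{gathered}
\partial_tf_\alpha+v\cdot\nabla_xf_\alpha+\frac{e_\alpha}{m_\alpha}E\cdot\nabla_vf_\alpha=0,\qquad\alpha=\pm,\\
E=-\nabla\Phi,\qquad-\Delta\Phi=n_0+\int_{\R^3}(f_+-f_-)\,dv.
\end{gathered}
\end{equation}
Here $e_\pm=\pm1$ are the charges, $m_\pm>0$ are the masses of the particles, and the constant $n_0$, possibly zero, is a fixed background charge. The total charge is always assumed to vanish.

Any pair $\mu=(\mu_+(v),\mu_-(v))$ is a stationary state. A solution is Landau damped in both time directions if
\[
\lim_{t\to-\infty}f(t,x+tv,v)=h^\inn(x,v),\qquad\lim_{t\to+\infty}f(t,x+tv,v)=h^\out(x,v).
\]
Then $f$ converges weakly to the averages $\mu^\inn$, $\mu^\out$ of $h^\inn$, $h^\out$ in $x$, and we say that it \emph{connects} these states. If the convergence includes the second moments and the field energy tends to zero, the two states have the same values of
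\begin{equation}\label{inv}
\int\mu_+,\qquad\int\mu_-,\qquad\sum_\alpha m_\alpha\int v\,\mu_\alpha,\qquad\sum_\alpha m_\alpha\int|v|^2\mu_\alpha.
\end{equation}
Whether collisionless relaxation selects particular final states is an old question, for which Lynden-Bell \cite{LB} proposed a statistical answer.

The damping was found by Landau \cite{L} for the linearized equation. Caglioti and Maffei \cite{CM}, and then Hwang and Vel\'azquez \cite{HV}, constructed nonlinear damped solutions by assigning the state at one end of the time axis. Mouhot and Villani \cite{MV,MV2} controlled both ends. They showed that an analytic neighborhood of a stable equilibrium is filled with connecting orbits, which in general are heteroclinic. Gevrey data are treated in \cite{BMM,GNR}, and two species in \cite{DZ}. The scattering map $h^\inn\mapsto h^\out$ for small Gevrey data is constructed in \cite{IPWW} and \cite{BCGIR}. In these two-sided results $\mu^\inn$ and $\mu^\out$ are both close to one stable equilibrium, and the question of which pairs can be connected is left open.

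We answer this question for \eqref{VP}, up to closure. Let $\mu^\inn,\mu^\out\ge0$ be any two states with a finite moment of order $q\ge2$ and the same invariants \eqref{inv}. We prove in Theorem \ref{main} that a single smooth positive solution connects two states which are arbitrarily close to them in $L^1(\jv^qdv)$. Thus no further continuous conservation law, and no continuous $H$-theorem, relates the past to the future. For the 2D Euler equation, Shnirelman \cite{Sh} joins flows with the same energy and momentum by means of a small external force. Here there is no force.

We prescribe the field first and then look for particles which generate it, as in Schwarzschild's method for galaxies \cite{S}. The field is a long sequence of weak pulses. Each pulse moves the mean state a little, because it meets a structure which has been hidden at high frequency in the asymptotic datum. These structures produce plasma echoes. We make the echoes small by means of auxiliary pulses, and cancel what remains with a small mass of particles that never meet the field. The cancellation rests on the back-projection formula for the X-ray transform \cite{H}. Auxiliary particles are used to shape the field also in Glass's work on controllability \cite{G}, and examples of solutions with no field for $t>0$ can be found in \cite{Z}.

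\vskip.3cm
In Section 2 we introduce the pulses and the two cancellation lemmas. In Section 3 we construct exact solutions with one pulse, and join the two states by a chain of them. In Section 4 we merge the chain into one solution. Section 5 compares the result with the perturbative theory. Two technical proofs are in the appendices.

\section{The problem with a prescribed field}

We fix an integer $q\ge2$ and set $M=q+5$. We write $\bar h(v)$ for the average of $h(x,v)$ in $x$, and omit the species index when a statement holds for both. Let $\A$ be the Fr\'echet space of smooth functions $h$ such that $\jv^M\mathcal Dh$ is bounded for every product $\mathcal D$ of the operators $\partial_{x_j}$, $\partial_{v_j}$, $v\cdot\nabla_x$. We use the norms
\[
\|h\|=\|\jv^{q+3}h\|_{L^2},\qquad
\NN(r)^2=\sum_{\xi\in\Z^3\setminus0}\ \sum_{j\le q+1}|\xi|^{1-2j}\int_\R|\partial_t^j\hat r(t,\xi)|^2dt,
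\]
and also the restrictions of $\NN$ to time intervals. Note that $\|\jv^{-M}\|<\infty$ and $\|\jv^qh\|_{L^1}\le C\|h\|$.

Let $\Phi$ be a given smooth potential, compactly supported in time. On each interval without field, a solution of the linear Vlasov equation has the form $h(x-tv,v)$. We call $h$ its \emph{profile}. The first profile is \emph{incoming} and the last is \emph{outgoing}; any profile determines the others. We denote by $\rho_\alpha[h]$ the spatial density of the solution minus its spatial mean, and by $\rho_0[h]$ the same quantity for free transport. A neutral pair $(h_+,h_-)$ solves \eqref{VP} if and only if the \emph{residual}
\[
r=\rho_+[h_+]-\rho_-[h_-]+\Delta\Phi
\]
vanishes. By Plancherel's formula in the direction of $\xi$, and the Cauchy-Schwarz inequality in the other two,
\begin{equation}\label{free}
\NN(\rho_0[h])\le C\|h\|.
\end{equation}

Let $X(t;x,v)$ be the characteristic which equals $x+tv$ in the far past, and let $X^\sigma$ be the one for the potential $\Phi(\cdot+\sigma)$. Then
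\begin{equation}\label{shift}
X(t+\sigma;x,v)=X^\sigma(t;x+\sigma v,v).
\end{equation}
On bounded time intervals, $X^\sigma-x-tv$ and $\dot X^\sigma-v$ are bounded with all their derivatives in $(x,v,\sigma)$. By \eqref{shift}, the passage from one profile to another preserves $\A$, and the residual of a pair in $\A$ is a Schwartz function.

\subsection{Pulses}
For an open set $U\subset(-\frac1{10},\frac1{10})\times\T^3$, a \emph{pulse} in $U$ is a potential $\varphi=\partial_1\partial_2\partial_3\tilde\varphi$, where $\tilde\varphi$ is smooth and vanishes with all its derivatives outside $U$. It is \emph{weak} if $\|\varphi\|_{C^{k_0}}<\kappa_0$, with constants fixed in Appendix B. For a weak pulse and $|t|\le2$, the map $x\mapsto z=X(t;x,v)$ is a diffeomorphism close to a translation. The density of the incoming profile $h$ is then
\begin{equation}\label{dens}
\int h\big(x(t,z,v),v\big)\det\partial_zx(t,z,v)\,dv,
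\end{equation}
and its time derivatives are computed by \eqref{shift}.

For $i=1,2,3$, with cyclic indices, we write
\[
y=(x_{i+1},x_{i+2}),\qquad u=v_i,\qquad p=(v_{i+1},v_{i+2}).
\]
We use two kinds of pulses. To each kind we associate a smooth function $\zeta\ge0$ on $\T^2$, with mean one.

A \emph{main} pulse lives in $U_0=\{|t|<10^{-5},\ |x|_\infty<10^{-5}\}$. Here $\zeta$ is a fixed function of $y_1$, which vanishes for $|y_1|\le1/1000$ and is at least $1$ for $|y_1|\ge1/600$.

A \emph{scrambling} pulse depends on a small $\delta>0$ and on a primitive vector $l\in\Z^2$ not parallel to $e=(1,0)$. It lives in
\[
U_{\delta,l}=\{100|l||t|<\delta,\ \ \mathrm{dist}(l\cdot y,2\pi\Z)>\delta\ \text{ for }i=1,2,3\}.
\]
Here $\zeta=\zeta^\delta(l\cdot y)$, with $\zeta^\delta$ supported in $[-\delta/2,\delta/2]$ modulo $2\pi$.

In both cases, the line $x+tv$ misses $U$ if, for some $i$, $\zeta(y)\ne0$ and $|p|_\infty\le16$. For a scrambling pulse and any fixed $v$, the set of $x$ whose line misses $U$ has measure at most $\delta$.

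A \emph{configuration} is a finite sum $\Phi=\sum_j\varphi_j(t-t_j,x)$ of weak pulses, with integer times $t_1\ge0$, $t_{j+1}\ge10^4(t_j+1)$. The intervals $[t_j-1,t_j+1]$ are its \emph{windows}. Its \emph{free set} consists of the $(x,v)$ whose line misses all the translated sets $U_j$. These lines are characteristics for both species. The norms $\|\cdot\|$ of the profiles of one solution are comparable, with a constant depending only on the number of pulses.

We fix a smooth $\psi(p)\ge0$, supported in $[-16,16]^2$ and at least $1$ on $[-15,15]^2$, and define
\[
\chi(y,p)=\psi(p)\prod_j\zeta_j(y+t_jp),\qquad D(t,y)=\int\chi(y-tp,p)\,dp.
\]
For each $i$, the weight $\chi$ is supported in the free set. All the derivatives of $D$ are bounded. The next lemma, proved in Appendix A, gives bounds which do not depend on $\delta$.

\begin{lemma}\label{weights}
To each configuration we can associate a number $\E\ge0$, which is zero if there are no scrambling pulses, with the following properties.

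(a) If there are $N$ main pulses, then outside the windows
\[
D\ge c_N-C\E,\qquad|\partial^\gamma D|\le C_N+C\E\quad(|\gamma|\le q+1),
\]
with $c_N>0$.

(b) Add a pulse at time $L\to\infty$. The upper limit of the new value of $\E$ is at most $C\E$ for a main pulse, and at most $\E+C'/|l|$ for a scrambling pulse. Here $C'$ depends on $\delta$ and on the old configuration.
\end{lemma}

\subsection{Cancellation of the residual}
We split the modes $\xi\ne0$ into three sets, on the $i$-th of which $|\xi_i|=|\xi|_\infty$. We call $\Pi_i$ the corresponding Fourier projections, and $|D_i|$ the multiplier $|\xi_i|$.

\begin{lemma}\label{outside}
Consider a configuration with $N$ main pulses and $\E$ small, depending on $N$. Let $r$ be a Schwartz function with zero spatial mean, vanishing on the windows. There is $H=\sum_i\chi(y,p)G_i\in\A$, depending linearly and continuously on $r$, such that $\bar H=0$, $\rho_0[H]=r$ and
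\[
\sum_i\iint\jv^q\chi|G_i|\,dx\,dv\le C_N\,\NN(r).
\]
\end{lemma}
\begin{proof}
Set $a=\Pi_ir/D(t,y)$, extended by zero on the windows, and
\[
G_i(x,v)=\frac1{2\pi}\int(|D_i|a)(\tau,x+\tau v)\,d\tau.
\]
For bounded $p$ this is a Schwartz function with zero mean in $x_i$. Since $\int e^{ik(\tau-t)u}du=2\pi\delta_0(\tau-t)/|k|$, we have $\rho_0[\chi G_i]=Da=\Pi_ir$. For fixed $(y,p)$, Plancherel's formula gives
\[
\iint u^{2j}|G_i|^2dx_i\,du=\frac1{2\pi}\iint\big||D_i|^{\frac12-j}(\partial_t+p\cdot\nabla_y)^ja\big|^2(\tau,x_i,y+\tau p)\,dx_i\,d\tau.
\]
We multiply by $\chi$ and integrate in $(y,p)$. By Lemma \ref{weights}, and since $|\xi|\le2|\xi_i|$ on the range of $\Pi_i$, we get $\iint\langle u\rangle^{2q+2}\chi|G_i|^2\le C_N\NN(r)^2$. We conclude by the Cauchy-Schwarz inequality, because $\iint\chi\,dy\,dp=\int D\,dy\le C_N$.
\end{proof}

Inside a window we must use particles which feel the field. The following lemma is proved in Appendix B.

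\begin{lemma}\label{inside}
Let $\varphi$ be a weak pulse at time $0$, and let $\chi\not\equiv0$ be the weight of some configuration. For $L\ge L_0(\chi,\varphi)$ and every $r\in C^\infty([-1,1]\times\T^3)$ with zero spatial mean, there is an incoming ion profile
\[
H=\sum_i\chi(y-Lp,p)H_i(x,v)\in\A,
\]
linear and continuous in $r$, with $\bar H=0$, such that $\rho_+[H]=r$ for $|t|\le1$ and $\rho_0[H]=0$ for $|t|\ge6$. Moreover
\[
|H|\le C\,\frac{\sup\chi}{\iint\chi}\,\|r\|_{C^{j_0}}\jv^{-M}.
\]
The constants $C,j_0$ are independent of $\chi$ and $L$, and uniform for $\varphi$ in a bounded subset of $C^\infty$. If $\chi=\psi$, no condition on $L$ is needed, and the same uniformity holds for all the seminorms of $H$.
\end{lemma}

\section{The problem with one pulse}

\subsection{The first order displacement}
We call $(\varphi,w)$ \emph{admissible} if $\varphi$ is a main pulse, not necessarily weak, $w_\pm\in C_c^\infty(\T^3\times\R^3)$, $\bar w_\pm=0$ and $\rho_0[w_+-w_-]=0$. We set
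\[
\Psi(x,v)=\int\varphi(t,x+tv)\,dt,\qquad Q_\alpha(\varphi,w)=\frac{e_\alpha}{m_\alpha}\,\mathrm{div}_v\int w_\alpha\nabla_x\Psi\,dx.
\]
The pulse $\kappa\varphi$ changes the velocities by $-\kappa(e_\alpha/m_\alpha)\nabla_x\Psi+O(\kappa^2)$. It therefore changes the average of $w$ by $\kappa Q+O(\kappa^2)$.

\begin{lemma}\label{span}
The closed linear span of the pairs $Q(\varphi,w)$ in $C_c^\infty(\R^3)^2$ contains every pair for which the quantities \eqref{inv} vanish.
\end{lemma}
\begin{proof}
By the Hahn-Banach theorem, it is enough to show that a pair of distributions $(a_+,a_-)$ which annihilates every $Q$ is a combination of the functionals \eqref{inv}.

Given $v_0$, the gradient and the Hessian of $\Psi$ in $x$ at $(0,v_0)$ can be chosen at will. Indeed, we can take $\varphi$ equal, near the line $tv_0$, to a short bump in $t$ times any polynomial in $x-tv_0$.

Choosing $w_+=w_-$ we find $(\nabla a_+/m_+-\nabla a_-/m_-)\cdot\nabla_x\Psi=0$. Hence $a_\alpha=m_\alpha a+c_\alpha$ for some distribution $a$.

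Next we choose $w_-=0$ and $w_+=\mathcal JG$, where $G\in C_c^\infty$ and $\mathcal J=\partial_{x_i}\partial_{v_j}-\partial_{x_j}\partial_{v_i}$ is John's operator \cite{J}. Its symbol vanishes at the frequencies $(\xi,t\xi)$, so $w$ is admissible. Since $\mathcal J\Psi=0$, we get
\[
0=\mathcal J(\nabla a\cdot\nabla_x\Psi)=\sum_k\big(\partial_k\partial_ja\,\partial_{x_k}\partial_{x_i}\Psi-\partial_k\partial_ia\,\partial_{x_k}\partial_{x_j}\Psi\big).
\]
Thus $\nabla^2a$ commutes with all symmetric matrices and is a multiple of the identity. It follows that $a$ is a combination of $1$, $v$ and $|v|^2$.
\end{proof}

\subsection{A chain of exact solutions}
\begin{Proposition}\label{chain}
Let $\mu^0,\mu^*$ be neutral states with the same invariants \eqref{inv}. Assume that each component is the sum of $\eps_0\jv^{-M}$, $\eps_0>0$, and of a nonnegative function in $C_c^\infty$. Given $\eps>0$, there are $N$, weak main pulses $\varphi^n$ with $\|\varphi^n\|_{C^{q+1}}<\eps$, homogeneous states $\mu^n\in\A$, and $w^n\in\A$, such that:

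(a) $\mu^n\ge\frac12\eps_0\jv^{-M}$, $\bar w^n=0$, $|w^n|\le\mu^n/4$;

(b) for $0\le n<N$, the incoming profile $\mu^n+w^n$ and the potential $\varphi^n$ solve \eqref{VP}, and the outgoing profile has average $\mu^{n+1}$;

(c) $\|\mu^N-\mu^*\|<\eps$.
\end{Proposition}
\begin{proof}
By Lemma \ref{span} there are admissible $(\varphi_j,w_j)$, $1\le j\le s$, for which $\sup\jv^M|\mu^*-\mu^0-\sum_jQ(\varphi_j,w_j)|$ is as small as we wish. Since $Q$ is bilinear, we can assume $|w_j|\le\eps_0\jv^{-M}/16$. We take $1/\kappa$ to be a large integer and $N=s/\kappa$, and we run cyclically through the pulses $\kappa\varphi_j$.

Suppose that $\mu^n\ge0$ has been constructed, and that $j$ is the current index. For $\kappa=0$ the residual of $\mu^n+w_j$ vanishes. By \eqref{dens}, on the window it is $O(\kappa)$ in $C^\infty$, with constants which depend on $\mu^n$ only through its masses. These do not depend on $n$. We cancel it by Lemma \ref{inside} with $\chi=\psi$, adding an ion profile $H'=O(\kappa)$. The remaining residual is $O(\kappa)$ in the Schwartz space, with constants depending on seminorms of $\mu^n$. We cancel it by Lemma \ref{outside}, adding $H''$. We set $w^n=w_j+H'+H''$, and define $\mu^{n+1}$ by (b).

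Since $H''$ is supported in the free set, it does not contribute to $\mu^{n+1}$. Since $\bar H'=0$, the contribution of $H'$ is $O(\kappa^2)$. Therefore, in every seminorm,
\[
\mu^{n+1}=\mathcal P_n\mu^n+\kappa Q(\varphi_j,w_j)+O(\kappa^2),
\]
with constants independent of $n$. Here $\mathcal P_n\mu$ is the outgoing average of the incoming profile $\mu$. By the chain rule, $\mathcal P_n$ has norm at most $1+C_k\kappa$ for the norm $\max_{|\gamma|\le k}\sup\jv^M|\partial^\gamma\mu|$. Moreover $\mathcal P_n\mu=\mu+O(\kappa^2)$ on bounded subsets of $\A$, because $\nabla_x\Psi$ has zero average.

By the discrete Gronwall lemma, $\mu^n$ differs by $O(\kappa)$, in every seminorm, from $\mu^0+\frac nN\sum_jQ(\varphi_j,w_j)$. For small $\kappa$ this closes the induction and gives $H''=O(\kappa)$, (a) and (c).
\end{proof}

\section{The problem with many pulses}

\subsection{Estimates for oscillating profiles}
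For a line $\ell=\R\xi$, with $\xi\in\Z^3$ primitive, we set $|\ell|=|\xi|$. We call $P_\ell$ the projection on the nonzero $x$-modes in $\ell$, and define
\[
\Lambda(h)=\sum_\ell|\ell|^{-4}\|P_\ell h\|\le C\|h\|.
\]
We parametrize the characteristics by their outgoing lines $x+tv$, and consider the Jacobi fields $J_\xi(t)=(\xi\cdot\nabla_x)X(t)$. A configuration is \emph{generic} if the following holds for both species, for all $\xi\in\Z^3\setminus0$, and for almost every $(x,v)$ outside the free set:
\begin{equation}\label{generic}
J_\xi(t)\ne0\ \text{ for all }t,\qquad\dot J_\xi(-\infty)\notin\ell\ \text{ for all }\ell.
\end{equation}
We also require the same property for each single pulse, with past and future exchanged.

\begin{lemma}\label{gen}
Fix a generic configuration and a set $U$. A dense set of weak pulses in $U$ gives a generic configuration when added at any allowed later time.
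\end{lemma}
\begin{proof}
If the outgoing line misses the new pulse, \eqref{generic} follows from the hypothesis. Otherwise the characteristic lies in $U$ during some interval, and $J_\xi\ne0$ from the new window on, because the pulse is weak.

We perturb $\varphi$ by a pulse which, near the characteristic, equals $\frac12\beta(s)(z-X(s))\cdot A(z-X(s))$. Here $A$ is a symmetric matrix and $\beta$ is concentrated near a time $s_0$ in that interval. The characteristic does not change. At earlier times, the variation of $J_\xi(t)$ is a nonzero constant times
\[
\int\beta(s)\Gamma(t,s)AJ_\xi(s)\,ds,
\]
where $\Gamma(\cdot,s)$ is the matrix Jacobi field with value $0$ and derivative $I$ at time $s$. Conjugate times are isolated, so we can choose $s_0$ for which $\Gamma(t,s_0)$ is invertible. Then the variations span $\R^3$. The same holds for $\dot J_\xi(-\infty)$, because $\partial_t\Gamma(-\infty,s)^T$ is the matrix Jacobi field which equals $I$ in the far past, and it is singular only at isolated times.

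On each compact set finitely many perturbations suffice. By the theorems of Sard and Baire, for a residual set of $\varphi$ the map $(x,v,t)\mapsto J_\xi(t)$ is transversal to $0$, and $(x,v)\mapsto\dot J_\xi(-\infty)$ is transversal to every $\ell$. The exceptional $(x,v)$ then lie in countably many smooth images of four-dimensional manifolds, which are null sets. The argument for a single pulse is the same, and there are only countably many conditions.
\end{proof}

\begin{lemma}\label{wkb}
In a generic configuration, consider the outgoing profile $A(x,v)e^{iL\xi\cdot v}$, $\xi\ne0$, and its incoming profile $h_L$, as $L\to\infty$.

(a) Suppose that $\|A\|<\infty$ and that $A$ vanishes on the free set. Then $\|\bar h_L\|+\Lambda(h_L)\to0$. Moreover, the $\NN$-norm of the density, restricted to the times outside the windows and before the last pulse, tends to $0$.

(b) Suppose that $A\in C_c^\infty$, and that $J_\xi\ne0$ on its support during the windows. Then the density is $O(L^{-\infty})$ in $C^\infty$ on the windows.

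Statement (a) also holds for a single pulse with past and future exchanged.
\end{lemma}
\begin{proof}
Let $S$ be the outgoing value of $\xi\cdot v$, as a function of the state $(X,V)$ at time $t$. Since the flow is canonical, $\nabla_VS=J_\xi(t)$ and $\nabla_XS=-\dot J_\xi(t)$. Integration by parts in $V$ gives (b).

For (a) we fix $\ell$. By \eqref{free} and genericity, we can assume that $A$ is smooth and compactly supported in the open set where $J_\xi$ never vanishes and $\dot J_\xi(-\infty)\notin\ell$. There $|J_\xi(t)|\ge c\langle t\rangle$ up to the last pulse. On an interval without field the profile is $A'e^{iLS}$, with $\nabla_vS-t\nabla_xS=J_\xi(t)$. The mode $\eta$ of the density is an integral whose phase has gradient $(L\nabla_xS-\eta,\,L\nabla_vS-t\eta)$. This vector has length at least $c(L+|\eta|+|t\eta|)$, so the $\NN$-norm is $O(L^{-\infty})$.

For $\eta\in\ell$, including $\eta=0$, the incoming phase satisfies $|L\nabla_xS-\eta|\ge c(L+|\eta|)$. Hence $\|\bar h_L\|+\|P_\ell h_L\|\to0$, and we sum over $\ell$ by dominated convergence.
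\end{proof}

The next lemma controls the echoes.

\begin{lemma}\label{echo}
Let $A\in\A$ with $\bar A=0$, and let $B$ be bounded with all its derivatives. Set $F_L=A(x,v)\,(B-\bar B)(x+Lv,v)$. Then
\[
\limsup_{L\to\infty}\big(\NN(\rho_0[F_L])+\|\bar F_L\|\big)\le C\Lambda(A)\max_{|\gamma|\le4}\sup|\partial_x^\gamma B|.
\]
\end{lemma}
\begin{proof}
We expand in Fourier series in $x$. The density of the term $A_\xi B_\eta$ is the Fourier transform of $A_\xi B_\eta$ in $v$, evaluated at $t(\xi+\eta)-L\eta$. If $\xi$ and $\eta$ are not parallel, this line goes to infinity with $L$, and the term has zero average. These terms are negligible by dominated convergence. The others sum to $\sum_\ell P_\ell A\,P_\ell B$. We conclude by \eqref{free} and the bound $\sup|P_\ell B|\le C|\ell|^{-4}\max\sup|\partial_x^\gamma B|$.
\end{proof}

\subsection{Estimates for approximate solutions}
We fix the chain of Proposition \ref{chain}. An \emph{approximate solution} consists of a generic configuration and of incoming profiles $h\in\A$, with the masses of $\mu^0$, whose residual $r$ vanishes on the windows. We also require the configuration to satisfy the following condition.

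\smallskip
(R) Every smooth function with zero spatial mean on the windows equals there $\rho_+[H]$, for some $H\in\A$ of zero mass which depends on it linearly and continuously.
\smallskip

We denote by $g$ the outgoing profile. When a pulse is added at time $L$, we write $\theta=x+Lv$ for the position at that time.

\begin{lemma}\label{repair}
Take an approximate solution with $\E$ small, and add at time $L$ a pulse given by Lemma \ref{gen}. Let $g_L\in\A$ be a profile for the interval before the new pulse, such that:

(i) the masses of $g_L-g$, and its densities on the old windows, are $O(L^{-\infty})$;

(ii) the residual of $g_L$ on the new window is $r_*(t-L,x)+O(L^{-\infty})$.

\noindent For large $L$ there is $H_L$ such that $g_L+H_L$ defines an approximate solution, and
\[
\limsup_{L\to\infty}\ \sup\jv^M|H_L|\le C\|r_*\|_{C^{j_0}}.
\]
Here $C$ depends only on $\delta$, on the number of pulses, and on bounds for the new pulse in $C^\infty$.
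\end{lemma}
\begin{proof}
We correct the masses with multiples of $\jv^{-M}$, and then the residual on the old windows by (R). These corrections are $O(L^{-\infty})$ in $\A$. The change of variable from $x$ to $\theta$ costs only powers of $L$, so (ii) still holds.

We now apply Lemma \ref{inside}, in the variable $\theta$, with the weight $\chi$ of the old configuration. The resulting profile is supported in the old free set, so its density vanishes for $t\le L-6$. Thus the old windows are not affected. The same two steps prove (R) for the new configuration. Finally $\iint\chi=\int D\,dy$ is bounded below by Lemma \ref{weights}, and $\sup\chi$ is bounded in terms of $\delta$ and of the number of pulses.
\end{proof}

\begin{Proposition}\label{glue}
For $0\le n\le N$ there are a constant $K_n$ and a function $\omega_n(\delta)$, tending to $0$ with $\delta$, with the following property. For each small $\delta$ there is a sequence of approximate solutions, with $n$ main pulses and $n$ scrambling pulses of parameter $\delta$, along which:

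(a) $K_n^{-1}\le\jv^Mg\le K_n$;

(b) $\E\to0$ and $\bar g\rightharpoonup\mu^n$;

(c) $\limsup\big(\NN(r)+\|\bar h-\mu^0\|+\|\bar g-\mu^n\|\big)\le\omega_n(\delta)$;

(d) the main pulses tend to $\varphi^0,\dots,\varphi^{n-1}$ and the scrambling pulses to $0$, in $C^\infty$.
\end{Proposition}
\begin{proof}
For $n=0$ we take $\Phi=0$ and $h=\mu^0$. To pass from $n$ to $n+1$ we add two pulses to each term of the sequence. In each case $L$ is chosen last, so large that the errors which vanish as $L\to\infty$ tend to zero along the sequence. The constants may depend on $n$ and on the chain, but not on $\delta$, except for the one in Lemma \ref{repair}.

We shall use the following remark. If $A\in\A$ and $\bar A=0$, then
\begin{equation}\label{osc}
A(x,v)B(\theta,v)=\sum_{\xi\ne0}A_\xi(v)e^{i\xi\cdot\theta}B(\theta,v)\,e^{-iL\xi\cdot v}.
\end{equation}
Let $B$ satisfy $\jv^{-M}B\in\A$. Integrating by parts in \eqref{dens}, we see that the density of \eqref{osc} on the new window is $O(L^{-\infty})$. Moreover \eqref{osc} tends weakly to zero in the variables $(\theta,v)$, before and after the new pulse. We write $\mathbf 1_0(\theta,v)$ for the indicator of the lines which miss the new pulse. Lemma \ref{wkb}(a) applies term by term to the product of \eqref{osc} with $1-\mathbf 1_0$.

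\emph{Step 1: the scrambling pulse.} We take $|l|$ so large that $\E\to0$ is preserved, by Lemma \ref{weights}. We then choose a very small pulse $\varphi$ by Lemma \ref{gen}, and set $g_L=g$. By \eqref{osc}, Lemma \ref{repair} applies with $r_*$ the residual of $\bar g$. This tends to $0$ with $\varphi$, so the correction is negligible.

Before the new window the residual is then unchanged, up to $o(1)$. To study later times we split
\[
g=\bar g+(g-\bar g)\mathbf 1_0+(g-\bar g)(1-\mathbf 1_0).
\]
The effect of the pulse on the first term tends to $0$ with $\varphi$. The second term has norm at most $C\sqrt\delta$, by (a). The third is negligible by Lemma \ref{wkb}.

We keep the same letters for the new sequence. It satisfies (a), (b), (c), with $CK_n$ and $\omega_n+C\sqrt\delta$ in place of $K_n$ and $\omega_n$. If $\mathcal F$ is its free set, it also satisfies
\begin{equation}\label{scr}
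\limsup\big(\Lambda(g)+\|g\mathbf 1_{\mathcal F}\|\big)\le C\sqrt\delta.
\end{equation}

\emph{Step 2: the main pulse.} We choose $\varphi\to\varphi^n$ by Lemma \ref{gen}. Let $W$ be Fourier truncations in $x$ of $w^n/\mu^n$, converging to it and with $|W|\le1/2$. Consider the set of $(x,v)$ for which $J_\xi$ vanishes in an old window, for some mode $\xi$ of $W$. It is closed and null. Hence there are $\beta\in C_c^\infty$, $0\le\beta\le1$, vanishing near this set and such that $\|(1-\beta)g\|\to0$. We define
\begin{equation}\label{product}
g_L(x,v)=g(x,v)\big(1+\beta(x,v)W(\theta,v)\big).
\end{equation}
Condition (i) of Lemma \ref{repair} follows from Lemma \ref{wkb}(b). Next we write
\[
g_L=b+A_1+A_2W,\qquad b=\bar g+\overline{\beta g}\,W,\quad A_1=g-\bar g,\quad A_2=\beta g-\overline{\beta g}.
\]
By \eqref{osc}, condition (ii) holds with $r_*$ the residual of $b(\theta,v)$.

The functions $\bar g$ and $\overline{\beta g}$ are bounded by $C\jv^{-M}$ and tend weakly to $\mu^n$. By \eqref{dens}, $r_*$ is bounded in $C^\infty$ and converges pointwise to the residual of $\mu^n+w^n$, which is zero. Thus $r_*\to0$ in $C^\infty$, and the correction of Lemma \ref{repair} is again negligible.

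Since $g/2\le g_L\le3g/2$, we obtain (a). The outgoing average has the same weak limit as that of $b$, namely $\mu^{n+1}$. With Lemma \ref{weights} this gives (b), and (d) is clear. To prove (c) we note that
\begin{equation}\label{bclose}
\limsup\|b-\mu^n-w^n\|\le C(\omega_n+\sqrt\delta),
\end{equation}
and consider three ranges of times.

Up to the last old window, the new contribution comes from $\beta gW$. Its part outside $\mathcal F$ is negligible by Lemma \ref{wkb}(a). Its part on $\mathcal F$ has norm at most $C\sqrt\delta$, by \eqref{scr}. This controls the residual at these times, and also the change of $\bar h$.

Between the last old window and the new one, the residual is the old one plus the charge densities of $b$ and of $A_2W$. The charge density of $\mu^n+w^n$ vanishes there, so the first is controlled by \eqref{free} and \eqref{bclose}. The second is at most $C\sqrt\delta$, by Lemma \ref{echo} and \eqref{scr}.

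After the new window, we compare $b$ again with the exact solution, using \eqref{bclose} and $\varphi\to\varphi^n$. The product of $A_1+A_2W$ with $1-\mathbf 1_0$ is negligible by Lemma \ref{wkb}. There remains $(A_1+A_2W)\mathbf 1_0$, which is transported freely.

Given $\eps'>0$, we replace $\mathbf 1_0$ by a fixed $B\in C_c^\infty$ with $\|\jv^{-M}(\mathbf 1_0-B)\|\le\eps'$. By (a), the error has norm at most $C\eps'$. The terms $A_1\bar B$ and $A_2\overline{WB}$ do not depend on $L$ and have zero average, so their contribution for $t\ge L$ vanishes as $L\to\infty$. By Lemma \ref{echo} and \eqref{scr}, the other terms contribute at most $C_{\eps'}\sqrt\delta$ to the residual and to the outgoing average. Hence (c) holds with
\[
\omega_{n+1}(\delta)=C\big(\omega_n(\delta)+\sqrt\delta\big)+\inf_{\eps'>0}\big(C\eps'+C_{\eps'}\sqrt\delta\big).\qedhere
\]
\end{proof}

\subsection{The connection result}
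\begin{Theorem}\label{main}
Let $q\ge2$ be an integer. Let $\mu^\inn,\mu^\out$ be neutral homogeneous states, with nonnegative components in $L^1(\jv^qdv)$ and with the same invariants \eqref{inv}. For every $\eps>0$ there is a positive solution $f_\pm\in C^\infty(\R\times\T^3\times\R^3)$ of \eqref{VP}, with incoming and outgoing profiles in $\A$, such that:

(a) $E$ is compactly supported in time, and $\|E\|_{C^q(\R\times\T^3)}\le\eps$;

(b) $f$ converges weakly to homogeneous states $\nu^\inn$ as $t\to-\infty$ and $\nu^\out$ as $t\to+\infty$, with
\[
\sum_\alpha\int\jv^q\big(|\nu_\alpha^\inn-\mu_\alpha^\inn|+|\nu_\alpha^\out-\mu_\alpha^\out|\big)\,dv\le\eps.
\]
\end{Theorem}
\begin{proof}
We approximate the two states by nonnegative functions in $C_c^\infty$. Any small discrepancy in \eqref{inv} is the value of these quantities on a small pair in $C_c^\infty$, which is a difference of two small nonnegative pairs. Adding one of them to each state, we restore the equality of the invariants. Adding the same small bump to both, we restore neutrality. Finally we add $\eps_0\jv^{-M}$ to all components. We obtain states $\mu^0,\mu^*$ as in Proposition \ref{chain}, arbitrarily close to $\mu^\inn,\mu^\out$.

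We apply that proposition, which fixes $N$ and therefore the constant $C_N$ of Lemma \ref{outside}. Only now we choose $\delta$. By Proposition \ref{glue} there is an approximate solution for which $\E$, $C_N\NN(r)$, $\|\bar h-\mu^0\|$ and $\|\bar g-\mu^N\|$ are as small as we wish. Its field satisfies (a), and $h>0$ because $g>0$.

Let $H=\sum_i\chi G_i$ be given by Lemma \ref{outside}. For small $\eps_1>0$ we set
\[
B=\sum_i\chi\,\big(G_i^2+\eps_1^2\jv^{-2M}\big)^{1/2}.
\]
Then $B\in\A$, $B\ge|H|$, and $\iint\jv^qB\le C_N\NN(r)+C\eps_1$. We take the incoming profiles
\[
h_++B-H,\qquad h_-+B.
\]
They are positive and neutral. The added particles lie in the free set, so both species transport them freely. Their net charge density is $-\rho_0[H]=-r$. The residual therefore vanishes, and we have a solution of \eqref{VP}. Its weak limits are $\bar h+\bar B$ and $\bar g+\bar B$, which proves (b).
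\end{proof}

\begin{Remark}
The solutions of the theorem conserve masses, momentum and energy. Hence the closure in $L^1(\jv^qdv)$ of the set of pairs connected by such solutions is exactly the set of neutral pairs with equal invariants \eqref{inv}. In particular, a continuous functional which never decreases from $\nu^\inn$ to $\nu^\out$ is a function of \eqref{inv}.
\end{Remark}

\begin{Remark}
Let $n_0=0$, and take centered Maxwellians of the same density, with temperatures $(T_+,T_-)$ in the past and $(T_+',T_-')$ in the future. The theorem applies whenever $T_++T_-=T_+'+T_-'$. Up to an arbitrarily small error, a collisionless plasma can thus transfer any part of the thermal energy of one species to the other, in either direction.
\end{Remark}

\section{Perturbative vs non-perturbative connections}

In \cite{MV,IPWW,BCGIR} the profiles are close to one equilibrium, and the echoes are controlled by Gevrey regularity. In our solutions only the field is small. By \eqref{product}, the profile is essentially a product of $N$ oscillating factors, and we claim no smallness for it. This is why the result does not contradict the nonlinear stability of Maxwellians, or the conservation of the Casimir functionals, which are not weakly continuous. Moreover, since the field is prescribed, we never invert a Volterra equation, and no Penrose condition appears.

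The result has two limitations. The end states are reached only up to $\eps$; in particular the solution has polynomial tails in $v$. Furthermore, the last step of the proof realizes the signed function $H$ by means of particles of both signs. For electrons in a fixed background we may take $\mu_+^\inn=\mu_+^\out=0$, but the solution then contains mobile ions, of arbitrarily small mass and energy. We do not know whether they can be removed.

\appendix
\section{Proof of Lemma \ref{weights}}

Let $D_0$ be defined as $D$, with the scrambling factors omitted. We first bound it from below.

We translate the first main pulse to time $0$ and call $0=s_1<\dots<s_N$ the main times, so that $s_{j+1}\ge10^4s_j$. Suppose $|t-s_j|\ge1$ for all $j$. There is at most one $k\ge2$ with $|t|/100<s_k\le100|t|$. We impose on $p_1\in[-15,15]$ the following conditions, modulo $2\pi$:
\begin{gather}
|y_1-tp_1-\pi|\le1,\qquad|s_jp_1|\le1\quad(j\ne1,k),\label{strong}\\
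|y_1+(s_k-t)p_1|\ge1/600.\label{weak}
\end{gather}
They imply that all the main factors are at least $1$.

The frequencies $\lambda$ of the conditions \eqref{strong} are at least $1$, and the ratio of two consecutive ones is at least $100$. In any interval of length at least $30/\lambda$, such a condition holds on intervals of length $2/\lambda$ which fill at least a tenth of it. We can therefore impose the conditions one after the other, in order of increasing frequency.

If $k$ exists, let $s=|s_k-t|$. We insert \eqref{weak} after the conditions with $\lambda\le200s$. At that stage the intervals have length $d\ge1/(100s)$. We cut them into pieces of length between $\min(d,1/(2s))$ and $1/s$. Each piece contains an interval, of at least a third of its length, on which \eqref{weak} holds. This interval is longer than $30/\lambda$ for the next frequency, so the procedure continues. We obtain $D_0\ge c\,10^{-N}$.

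For a multi-index $n=(n_j)$, $n_j\in\Z^2$, set $\sigma=\sum n_j$ and $b=\sum t_jn_j$. Then
\[
D(t,y)=\sum_n\prod_j\hat\zeta_j(n_j)\,e^{i\sigma\cdot y}\,\hat\psi(t\sigma-b).
\]
The terms whose scrambling entries all vanish sum to $D_0$, whose derivatives are thus bounded in terms of $N$. Let $W(n)=\prod_j|\hat\zeta_j(n_j)|(1+|n_j|)^{q+1}$. We define
\[
\E=\sum\nolimits'W(n)\Big(\sup_t\langle t\sigma-b\rangle^{-q-2}+\mathbf 1_{\sigma\in\R e}\sup_{s\in\R}\langle se-b\rangle^{-q-2}\Big),
\]
where the sum runs over the other multi-indices, and $t$ lies outside the windows. This gives (a).

For (b), we add an entry $n'$, so that $\sigma$ and $b$ become $\sigma+n'$ and $b+Ln'$. We use dominated convergence as $L\to\infty$. The terms with $n'=0$ contribute at most $\E$, so let $n'\ne0$.

For a main pulse, $n'\in\R e$. If $\sigma\notin\R e$, the bracket tends to $0$. If $\sigma\in\R e$, each of its two terms is at most $\sup_s\langle se-b\rangle^{-q-2}$. This gives the bound $C\E$.

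For a scrambling pulse, $n'\in\Z l$. The second term tends to $0$, and so does the first unless $\sigma\in\Z l$. If $\sigma=0$ and $|b|\le|l|/2$, the first term is at most $C|l|^{-q-2}$, because $|t-L|\ge1$. In the remaining cases $|\sigma|+|b|\ge|l|/2$, and the total weight $W$ of these old multi-indices is $O(|l|^{-\infty})$. Since the sum of the weights in $n'$ is at most $C_\delta|l|^{q+1}$, we obtain the bound $\E+C'/|l|$. \qed

\section{Proof of Lemma \ref{inside}}

We normalize $\iint\chi=1$ and describe the construction for $i=1$. Throughout, $|t|,|\tau|\le2$ and $|p|_\infty\le16$.

\emph{The characteristics.} We write $X(t)=x+tv+Y(t)$, so that $\ddot Y=F(t,X)$ with $F=-\nabla\varphi/m_+$. The symbol $O(u^{-j})$ denotes a function bounded by $C\langle u\rangle^{-j}$, together with its derivatives in $(x,v)$ and with respect to space-time translations of $\varphi$. For any fixed number of derivatives, $C$ is proportional to $\kappa_0$ if $k_0$ is large enough.

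The force has zero mean in $x_1$. Let $F_1$ be its primitive in $x_1$ with zero mean. For $|u|\ge1$,
\[
uF(t,X)=\frac d{dt}F_1(t,X)-\big(\partial_t+(\dot X-ue_1)\cdot\nabla\big)F_1(t,X).
\]
The last term again has zero mean in $x_1$, so the same identity can be applied to it, and to $F_1$. We find
\begin{equation}\label{avg}
\dot Y=u^{-1}F_1(t,X)+O(u^{-2}),\qquad Y=O(u^{-2}).
\end{equation}

\emph{The ansatz.} We take $\vartheta_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and $\vartheta\in C_c^\infty(-6,6)$ equal to $1$ on $[-5,5]$. Let $\Theta$ be the Fourier multiplier in $(x_1,u)$ with symbol $\vartheta(k'/k)$ for $k\ne0$, and $0$ for $k=0$. It is the restriction of a classical symbol of order zero. For $a(t,x)$ with zero spatial mean, we set
\[
G=\frac1{2\pi}\int\vartheta_0(\tau)(|D_1|\Pi_1a)\big(\tau,X(\tau;x,v)\big)\,d\tau,\qquad H_1=\Theta G.
\]
By \eqref{shift}, each derivative of $G$ along $\partial_x$, $\partial_v$, $v\cdot\nabla_x$ is bounded by some $C^j$ norm of $a$. The same holds for $H_1$, because the commutators of $\Theta$ with $u\partial_{x_1}$ are multipliers of order zero. Thus all the powers of $u\partial_{x_1}$ are bounded on $H_1$ and on its derivatives. Since $H_1$ has zero mean in $x_1$, it decays rapidly in $u$. The support of $\vartheta$ gives $\rho_0[H]=0$ for $|t|\ge6$.

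\emph{Fixed transversal velocity.} For fixed $p$ and $n\in\Z^2$, let $\rho_{p,n}(t)$ be the image of $e^{in\cdot y}H_1\,dx\,du$ under $X(t)$. We claim that
\begin{equation}\label{claim}
\rho_{p,n}=e^{in\cdot(y-tp)}\vartheta_0\Pi_1a+\mathcal K_{p,n}a,\qquad\|\mathcal K_{p,n}\|+\|\nabla_p\mathcal K_{p,n}\|\le C\kappa_0\langle n\rangle^C,
\end{equation}
where the norms are those of operators on $L^2([-2,2]\times\T^3)$.

We first consider $(1-\Theta)G$. For a mode $\eta$ in the range of $\Pi_1$, the operator $1-\Theta$ annihilates $e^{i\eta\cdot(x+\tau v)}$. Moreover
\[
e^{i\eta\cdot X(\tau)}-e^{i\eta\cdot(x+\tau v)}=\int_0^1i\eta\cdot Y\,e^{i\eta\cdot(x+\tau v+\lambda Y)}\,d\lambda.
\]
The gradient of the phase in $(x_1,u)$ is $\eta_1((1,\tau)+O(\kappa_0))$. It lies well inside the cone where the symbol of $\Theta$ equals $1$. By non-stationary phase and \eqref{avg}, $(1-\Theta)e^{i\eta\cdot X(\tau)}$ and its derivatives are bounded by $C_j\kappa_0\langle\eta\rangle^{-j}\langle u\rangle^{-2}$, for the finitely many $j$ that we need. By \eqref{dens}, the contribution of $(1-\Theta)G$ satisfies the bound in \eqref{claim}.

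For $G$, the kernel from $\hat a(\tau,\eta)$ to the mode $\xi$ at time $t$ is
\[
\frac{|\eta_1|}{2\pi}\,\vartheta_0(\tau)\iint e^{in\cdot y}e^{i\eta\cdot X(\tau)-i\xi\cdot X(t)}\,dx\,du.
\]
We use the variables
\[
z=X(t),\qquad u'=u+\frac\eta{\eta_1}\cdot\frac{Y(\tau)-Y(t)}{\tau-t}.
\]
The phase becomes $(\eta-\xi)\cdot z+(\tau-t)(\eta_1u'+\eta_\perp\cdot p)$, where $\eta_\perp=(\eta_2,\eta_3)$. The Jacobian is $1+O(u^{-2})$. To see this, we differentiate \eqref{avg} in $u$ at fixed $x+tv$, obtaining
\[
\partial_u\dot Y(s)=u^{-1}(s-t)\ddot Y(s)+O(u^{-2}).
\]
After an integration by parts, the mean of this expression over $s\in[t,\tau]$ is $O(u^{-2})$. All the other terms of the Jacobian contain a derivative of $Y(t)$.

The amplitude is therefore $e^{in\cdot(z_\perp-tp)}(1+O(\langle n\rangle^Cu^{-2}))$. By Fourier inversion, the leading part gives the first term in \eqref{claim}. Integrating by parts in $(z,u')$, we bound the rest of the kernel, and its gradient in $p$, by
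\[
C\kappa_0\langle n\rangle^C\,|\eta|\,\langle(\tau-t)\eta\rangle^{-2}\langle\xi-\eta\rangle^{-4}.
\]
Schur's test now gives \eqref{claim}.

\emph{Inversion.} We expand $\chi=\sum_n\chi_n(p)e^{in\cdot y}$. The contribution of $i=1$ to the density is $\sum_n\int\chi_n(p)e^{-iLn\cdot p}\rho_{p,n}\,dp$. The function $\chi_0$ is a probability density. For $n\ne0$ we integrate by parts in $p$. Summing over $i$, we obtain
\[
\rho_+[H]=\vartheta_0a+\mathcal Ka,\qquad\|\mathcal K\|\le C\kappa_0+C_\chi/L.
\]
We fix $\kappa_0$ and $L_0$ so that $\|\mathcal K\|\le1/2$. We extend $r$ linearly to a compactly supported function, and solve $a+\vartheta_0\mathcal Ka=r$ in $L^2$. Then $\rho_+[H]=r$ for $|t|\le1$.

Conjugating $\vartheta_0\mathcal K$ by a space-time translation amounts, by \eqref{shift}, to translating $\varphi$, $\vartheta_0$, $\vartheta$ and the weight. The estimates above hold for all derivatives with respect to this translation, with constants depending on higher norms of $\varphi$. The terms with $n\ne0$ remain $O(1/L)$. Hence all the iterated commutators of $\vartheta_0\mathcal K$ with $\partial_t$ and $\partial_x$ are bounded on $L^2$, and $\|a\|_{H^j}\le C_j\|r\|_{H^j}$ for every $j$. For fixed $j$ and large $L$, the constant does not depend on $\chi$ or $L$. Together with the bounds on $H_i$, this proves the lemma. If $\chi=\psi$, only the term $n=0$ is present. \qed

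\end{document}
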